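\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\eps}{\epsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{The Avoidance Principle at Different Times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a sharp avoidance principle that compares two mean curvature flows at two different times. If $X$ and $Y$ are weak set flows, compact or not, in a complete $(m+1)$-manifold with nonnegative Ricci curvature, then
\[
d(X(s),Y(t))^2\ge d(X(0),Y(0))^2-2m(\sqrt s-\sqrt t)^2 .
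\]
Equality, at a positive distance that is attained, forces the manifold to contain a piece of a metric cone or of a product. The inequality has a sharp version for every lower bound on Ricci curvature, and nothing else is assumed about the manifold. It gives a sharp estimate of Li--Yau type for the level set equation and a Liouville theorem for ancient flows.

In Euclidean space, we also show that Minkowski sums of weak set flows are weak set flows. This gives a Brunn--Minkowski inequality for the extinction times of arbitrary compact sets.
\end{abstract}

\maketitle

\section{Introduction}

Disjoint closed hypersurfaces cannot collide while they move by mean curvature. Ilmanen~\cite{Ilm94} showed that in Euclidean space this remains true through singularities, for arbitrary weak set flows, provided one of the two is compact. Hershkovits and White~\cite{HW} extended that result to Riemannian manifolds. White~\cite{W} then removed the compactness assumption. He proved that $e^{-\Lambda t}d(X(t),Y(t))$ is nondecreasing for any two weak set flows in a complete manifold with $\Ric\ge\Lambda$, if the injectivity radius is positive and the curvature tensor and all its derivatives are bounded.

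Those theorems compare the flows at equal times, and the dimension plays no role in them. For the heat equation, the analogous statement is the Bakry--\'Emery gradient estimate. It is the dimension-free part of a stronger estimate of Li--Yau type, which also controls the time derivative. For mean curvature flow, the standard estimate that compares different times is Hamilton's Harnack inequality~\cite{Ham}, and it requires convexity.

This paper shows that arbitrary weak set flows satisfy a sharp inequality between different times, and that it needs only the lower bound on Ricci curvature. Let the ambient dimension be $m+1$, write $\Lambda=m\kappa$, and let $S$ solve $S''+\kappa S=0$ with $S(0)=0$ and $S'(0)=1$. Put
\[
Q(r)=\int_0^r S,\qquad
\theta(t)=\int_0^t e^{-2\Lambda\tau}\,d\tau,\qquad
E(s,t)=\theta\Big(\frac{s+t}2\Big)-\sqrt{\theta(s)\theta(t)} .
\]

\begin{theorem}[Space-Time Avoidance Theorem]\label{main}
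Let $N$ be a complete, connected Riemannian $(m+1)$-manifold with $\Ric\ge\Lambda$, and let $X$ and $Y$ be weak set flows in $N$. If $s,t\ge0$ and if $X(s)$ and $Y(t)$ are nonempty, then
\begin{equation}\label{main-ineq}
e^{-\Lambda(s+t)}\,Q\big(d(X(s),Y(t))\big)\ge Q\big(d(X(0),Y(0))\big)-2m\,E(s,t).
\end{equation}
In particular, if $\Ric\ge0$, then
\begin{equation}\label{flat-ineq}
d(X(s),Y(t))^2\ge d(X(0),Y(0))^2-2m(\sqrt s-\sqrt t)^2 .
\end{equation}
\end{theorem}

For every $\Lambda$ and all $0<s<t$, suitable concentric spheres in the space form give equality (Remark~\ref{sharp}). The case $s=t$ says that $e^{-\Lambda t}S\big(\frac12d(X(t),Y(t))\big)$ is nondecreasing. Since $S(r)/r$ is monotone, this implies White's conclusion, now with no hypothesis on the injectivity radius or on the full curvature tensor. Without a lower Ricci bound, a flow can arrive from infinity in finite time~\cite[\S3]{HW}.

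For $\Lambda=0$, we describe the case of equality.

\begin{theorem}[Rigidity]\label{rigid}
Suppose that $\Ric\ge0$, that $s,t>0$, and that equality holds in~\eqref{flat-ineq}. Suppose also that $d(X(s),Y(t))$ is positive and is attained by a pair of points. For every $\tau<1$ close enough to $1$, there is an open subset of $N$ isometric to
\[
(0,D)\times\Sigma,\qquad dr^2+\Big(\sqrt s+(\sqrt t-\sqrt s)\frac rD\Big)^2g_\Sigma ,
\]
where $D=d(X(\tau s),Y(\tau t))$ and $(\Sigma,g_\Sigma)$ is complete. Each radial segment runs from $X(\tau s)$ to $Y(\tau t)$.
\end{theorem}

That region is an annulus in a metric cone if $s\ne t$, and a product if $s=t$.

The infinitesimal form of Theorem~\ref{main} is an estimate for the level set equation.

\begin{theorem}\label{gradient}
Let $N$ be as in Theorem~\ref{main}. Let $u$ be a continuous viscosity solution of $u_t=|\nabla u|\operatorname{div}(\nabla u/|\nabla u|)$ on $N\times[0,\infty)$, and suppose that $u(\cdot,0)$ is $L$-Lipschitz. Then $u$ is locally Lipschitz in space and time for $t>0$, and
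\begin{equation}\label{BL}
|\nabla u|^2+\frac{2\theta(t)}m\,u_t^2\le e^{-2\Lambda t}L^2\qquad\text{almost everywhere.}
\end{equation}
\end{theorem}

The constants in~\eqref{BL} are those of the Bakry--Ledoux estimate~\cite{BL} for the heat equation, with $m$ as the dimension. Equality holds identically when $u(\cdot,0)$ is the distance to a point in the space form. Section~\ref{consequences} contains further consequences. One is that if $\Ric\ge0$, then two ancient flows whose distance is always at least $\delta$ sweep out regions that are themselves at distance at least $\delta$.

In Euclidean space, \eqref{flat-ineq} reflects a linear structure. Let $F_t(A)$ be the level set flow of a closed set $A$, and let $T(A)=\sup\{t:F_t(A)\neq\emptyset\}$ be its extinction time.

\begin{theorem}\label{BM}
If $A,B\subset\RR^{m+1}$ are nonempty and compact, then
\[
F_s(A)+F_t(B)\subset F_{(\sqrt s+\sqrt t)^2}(A+B)\qquad(s,t\ge0).
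\]
Consequently $T(A+B)^{1/2}\ge T(A)^{1/2}+T(B)^{1/2}$.
\end{theorem}

Applied to $(1-\lambda)K$ and $\lambda K$ for a convex body $K$, the inclusion says that the square root of the arrival time of $K$ is concave. That is a known form of Hamilton's Harnack inequality; see~\cite{BoL}. Theorem~\ref{BM} assumes no convexity and no smoothness.

We now describe the proof of Theorem~\ref{main}. The proofs in~\cite{Ilm94,HW,W} insert a hypersurface between the two flows and let it move. Controlling that hypersurface at infinity is what requires bounded geometry in~\cite{W}. We insert only a point $z$. We run the two flows at different speeds and study the sum of the distances from $z$ to them. That sum is a supersolution of a uniformly parabolic equation in which second derivatives appear only through the Laplacian of $N$ (Proposition~\ref{key}). Hence noncompactness can be handled by an exhaustion function whose Laplacian is bounded above, and a lower Ricci bound provides one. The strong maximum principle for the same equation gives Theorem~\ref{rigid}.

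Several ingredients come from elsewhere. Running two diffusions at different speeds to detect the dimension is Kuwada's idea~\cite{Ku}, and \eqref{flat-ineq} is the counterpart of his Wasserstein estimate for the heat flow; see also~\cite{EKS}. Sums of distance functions are a classical tool for Ricci curvature, as in~\cite{AG} and in the proof of Frankel's theorem in~\cite{PW}. Colding and Minicozzi~\cite{CM} derived differential inequalities for the distance from one smooth minimal hypersurface or flow to another. A different way to localize avoidance, due to Ilmanen, is in~\cite[Appendix~C]{CCMS}. For Lipschitz graphs in Euclidean space, decay of order $t^{-1/2}$ for the curvature goes back to Ecker and Huisken~\cite{EH}. Space-time Minkowski combinations of viscosity solutions of other equations are studied in~\cite{ILS}. None of our results concerns flows whose initial distance is zero; those can collide~\cite[7.3]{Ilm92}.

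Sections~\ref{conventions} and~\ref{prelim} fix notation and recall what we need about weak set flows. Theorem~\ref{main} is proved in Section~\ref{main-section}, using an inequality established in Section~\ref{key-section}. Theorems~\ref{rigid}, \ref{gradient} and~\ref{BM} are proved in Sections~\ref{equality}, \ref{consequences} and~\ref{sums}. On a first reading one can take $\Lambda=0$, in which case $S(r)=r$ and $\theta(t)=t$.

\section{Conventions}\label{conventions}

Throughout, $N$ is a complete, connected Riemannian $(m+1)$-manifold with $\Ric\ge\Lambda=m\kappa$. The distance between two sets is the infimum of the distances between their points.

A \emph{weak set flow} is a closed set $X\subset N\times[0,\infty)$, with time slices $X(t)$, that has the following property. If a smooth mean curvature flow of closed embedded hypersurfaces is disjoint from $X$ when it starts, then it remains disjoint from $X$. By~\cite[\S7]{HW}, this is equivalent to the definition by barriers in~\cite[\S2]{HW}. Level set flows, supports of codimension-one integral Brakke flows, and smooth properly immersed flows are examples. The flow $F_t(A)$ is the largest weak set flow that starts from $A$; see~\cite[\S8]{HW}.

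Gradients, Hessians and Laplacians are spatial. Where $\nabla\phi\ne0$, we write $\Delta^\perp\phi$ for the trace of $\Hess\phi$ on the hyperplane $(\nabla\phi)^\perp$.

Let $C=S'=1-\kappa Q$. Let $r_\kappa=\pi/\sqrt\kappa$ if $\kappa>0$, and $r_\kappa=\infty$ otherwise. For $0<\ell<r_\kappa$ and $a,b\in\RR$, the solution of $J''+\kappa J=0$ with $J(0)=a$ and $J(\ell)=b$ is
\begin{equation}\label{J}
J(r)=\frac{aS(\ell-r)+bS(r)}{S(\ell)} .
\end{equation}
We put
\[
I(\ell;a,b)=\int_0^\ell\big(J'^2-\kappa J^2\big)\,dr=\frac{(a^2+b^2)C(\ell)-2ab}{S(\ell)} .
\]
Thus $I(\ell;a,b)=(a-b)^2/\ell$ if $\kappa=0$. Splitting the integral gives
\begin{equation}\label{split}
I(r;a,c)+I(\ell-r;b,c)=I(\ell;a,b)\qquad\text{if $0<r<\ell$ and $c=J(r)$.}
\end{equation}

\section{Preliminaries}\label{prelim}

The first two lemmas are quoted from \cite[Theorem~6]{HW} and \cite[Chapter~I, Theorem~4.2]{SY}. They use only completeness and the lower Ricci bound.

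\begin{lemma}\label{speed}
For each $\nu>0$ there is a $\delta>0$ such that, for every weak set flow $X$, the set $X(t')$ lies in the $\nu$-neighborhood of $X(t)$ whenever $t\le t'\le t+\delta$. In particular, a flow that is empty at some time stays empty.
\end{lemma}

\begin{lemma}\label{exhaustion}
There is a smooth proper function $h:N\to[0,\infty)$ with $\Delta h\le1$.
\end{lemma}

\begin{lemma}\label{test}
A closed set $X\subset N\times[0,\infty)$ is a weak set flow if and only if the following hold at each $(p,t)\in X$ with $t>0$:
\begin{enumerate}
\item $(p,t)$ is a limit of points of $X$ at earlier times.
\item If $\phi$ is smooth, if $\phi|X$ has a local minimum at $(p,t)$, and if $\nabla\phi(p,t)\neq0$, then $\phi_t\le\Delta^\perp\phi$ at $(p,t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a weak set flow, (1) follows from Lemma~\ref{speed}, and (2) is \cite[Theorem~8]{HW} applied to the barrier $\{\phi\le\phi(p,t)\}$.

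Conversely, assume (1) and (2). Let $\{f\le0\}$ be a smooth compact barrier on a time interval $[a,b]$ that misses $X$ before time $b$ and contains $(p,b)\in X$. The definition in~\cite[\S2]{HW} requires that $f(p,b)=0$ and that $f_t\le\Delta^\perp f$ at $(p,b)$. The first follows from (1). For the second, minimize
\[
f+d(\cdot,p)^4+(b-t)^2+\frac{\eps}{b-t}
\]
over the points of $X\cap\{t<b\}$ in a small compact neighborhood of $(p,b)$. By (1), the minimum tends to $0$ with $\eps$, so the minimizers tend to $(p,b)$. Apply (2) at the minimizers, discard the positive term $\eps/(b-t)^2$, and let $\eps\to0$.
\end{proof}

A \emph{clock} on $[0,b]$ is a smooth function $\sigma$ with $\sigma(0)=0$ such that either $\sigma'>0$ everywhere or $\sigma\equiv0$. Given weak set flows $X$, $Y$ and clocks $\sigma$, $\omega$, we write
\[
X_\tau=X(\sigma(\tau)),\quad Y_\tau=Y(\omega(\tau)),\quad
\alpha=\sqrt{\sigma'},\quad\beta=\sqrt{\omega'},\quad
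\gap(\tau)=d(X_\tau,Y_\tau).
\]
Suppose that the restriction of a smooth function $\phi$ to $\{(p,\tau):p\in X_\tau\}$ has a local minimum at a point where $0<\tau<b$ and $\nabla\phi\ne0$. Then
\begin{equation}\label{clock}
\phi_\tau\le\alpha^2\Delta^\perp\phi
\end{equation}
at that point. If $\sigma'>0$, this is Lemma~\ref{test}. If $\sigma\equiv0$, both sides vanish. The same holds for $Y$ with $\beta$ in place of $\alpha$. By Lemma~\ref{speed}, for each $\nu>0$ there is a $\delta>0$ such that
\begin{equation}\label{no-drop}
\gap(\tau')\ge\gap(\tau)-\nu\qquad\text{for }\tau\le\tau'\le\tau+\delta .
\end{equation}

\section{The Space-Time Avoidance Theorem}\label{main-section}

The following proposition is proved in \S\ref{key-section}.

\begin{proposition}[Key Inequality]\label{key}
Let $\eta\ge0$, let $F(r_1,r_2)=r_1+r_2+\eta(r_1-r_2)^2$, and let $\phi(z,\tau)$ be smooth. Suppose that
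\[
F\big(d(p,z),d(q,z)\big)-\phi(z,\tau)\qquad(p\in X_\tau,\ q\in Y_\tau,\ z\in N)
\]
has a local minimum at a point $(p,q,z,\tau)$ with $0<\tau<b$. Suppose that $r_1=d(p,z)$ and $r_2=d(q,z)$ lie in $(0,r_\kappa)$, and that the partial derivatives $F_1$ and $F_2$ are positive at $(r_1,r_2)$. Then, at that point, for every $c\in\RR$,
\begin{equation}\label{key-ineq}
c^2\Delta\phi-\phi_\tau\le mF_1\,I(r_1;\alpha,c)+mF_2\,I(r_2;\beta,c)+8\eta c^2 .
\end{equation}
Similarly, if $d(p,z)-\phi(z,\tau)$, restricted to $p\in X_\tau$, has a local minimum at a point with $0<\tau<b$ and $0<r_1<r_\kappa$, then for every $c\in\RR$,
\begin{equation}\label{key-one}
c^2\Delta\phi-\phi_\tau\le m\,I(r_1;\alpha,c).
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
We first prove a comparison statement that is valid for any two clocks.

\begin{claim}\label{comparison}
If $D:[0,b]\to(0,r_\kappa)$ is smooth, if $D(0)\le\gap(0)$, and if
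\begin{equation}\label{ode}
D'=-m\,I(D;\alpha,\beta),
\end{equation}
then $\gap\ge D$ on $[0,b]$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{comparison}]
As $\mu\downarrow0$, the solutions of $D'=-mI(D;\alpha,\beta)-\mu$ with the same initial value converge uniformly on $[0,b]$ to the given solution. So it suffices to prove the claim with~\eqref{ode} replaced by the strict inequality
\begin{equation}\label{strict}
D'<-m\,I(D;\alpha,\beta).
\end{equation}
Let $\tau_*$ be the supremum of the $\tau$ such that $\gap\ge D$ on $[0,\tau]$. By~\eqref{no-drop}, $\gap(\tau_*)\ge D(\tau_*)$. Suppose that $\tau_*<b$.

Let $\nu>0$ be small. By~\eqref{no-drop}, there is a $\tau_1\le b$ with $\tau_*<\tau_1<\tau_*+\nu$ such that
\begin{equation}\label{almost}
\gap\ge D-\nu\qquad\text{on }[0,\tau_1].
\end{equation}
Let $h$ be as in Lemma~\ref{exhaustion}, let $\eta=\sqrt\nu$, and let $0<\eps<\nu$. For $0\le\tau<\tau_1$, $p\in X_\tau$, $q\in Y_\tau$ and $z\in N$, put
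\[
\Psi=F\big(d(p,z),d(q,z)\big)-D(\tau)+\eps h(z)+\frac{\eps}{\tau_1-\tau} .
\]
By the definition of $\tau_*$, there is a $\tau\in(\tau_*,\tau_1)$ and there are $p\in X_\tau$ and $q\in Y_\tau$ with $d(p,q)<D(\tau)$. Taking $z$ to be a midpoint of $p$ and $q$, we see that $\Psi$ takes negative values if $\eps$ is small. Fix such an $\eps$.

On $\{\Psi\le0\}$, the quantities $d(p,z)$, $d(q,z)$, $h(z)$ and $1/(\tau_1-\tau)$ are bounded. Since $X$ and $Y$ are closed, that set is compact. Hence $\Psi$ attains a negative minimum. At a minimum point, $\gap(\tau)\le r_1+r_2<D(\tau)$, so $\tau_*<\tau<\tau_1$. Moreover, by~\eqref{almost},
\[
D(\tau)-\nu\le r_1+r_2<D(\tau),\qquad \sqrt\nu\,(r_1-r_2)^2<\nu .
\]
Thus, as $\nu\to0$,
\[
\tau\to\tau_*,\qquad r_1,r_2\to\tfrac12D(\tau_*),\qquad F_1,F_2\to1 .
\]
For small $\nu$ we may therefore apply Proposition~\ref{key} with $\phi=D-\eps h-\eps/(\tau_1-\tau)$. Since $\Delta h\le1$, it gives
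\[
-D'(\tau)-\eps c^2\le mF_1\,I(r_1;\alpha,c)+mF_2\,I(r_2;\beta,c)+8\sqrt\nu\,c^2 .
\]
Let $\nu\to0$ with $c$ fixed. Then, at $\tau_*$,
\[
-D'\le m\,I(D/2;\alpha,c)+m\,I(D/2;\beta,c)\qquad\text{for all }c .
\]
With $c$ as in~\eqref{split}, the right side equals $mI(D;\alpha,\beta)$. This contradicts~\eqref{strict}, and Claim~\ref{comparison} is proved.
\end{proof}

Now fix $s$ and $t$, and let $d_0=d(X(0),Y(0))$. Both sides of~\eqref{main-ineq} are continuous in $\Lambda$. So if $\Lambda>0$, we may decrease $\Lambda$ slightly and assume, by Myers's theorem, that the diameter of $N$ is less than $r_\kappa$.

Define clocks on $[0,1]$ by
\[
\theta(\sigma(\tau))=\tau\theta(s),\qquad\theta(\omega(\tau))=\tau\theta(t).
\]
Then $\sigma(1)=s$ and $\omega(1)=t$. The sets $X_\tau$ and $Y_\tau$ are nonempty by Lemma~\ref{speed}. Differentiating, we find that $\alpha^2e^{-2\Lambda\sigma}=\theta(s)$ and $\beta^2e^{-2\Lambda\omega}=\theta(t)$. Since
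\[
E(\sigma,\omega)=\theta\Big(\frac{\sigma+\omega}2\Big)-\tau\sqrt{\theta(s)\theta(t)},
\]
it follows that
\begin{equation}\label{E-prime}
\frac d{d\tau}E(\sigma,\omega)=\frac12e^{-\Lambda(\sigma+\omega)}(\alpha-\beta)^2\ge0 .
\end{equation}
In particular $E\ge0$. We may assume that $2mE(s,t)<Q(d_0)$, since otherwise the right side of~\eqref{main-ineq} is nonpositive. Then $0<d_0<r_\kappa$. Let $D$ be the maximal solution of~\eqref{ode} with $D(0)=d_0$ and with values in $(0,r_\kappa)$.

\begin{claim}\label{integral}
The solution $D$ exists on $[0,1]$, and
\begin{equation}\label{conserved}
e^{-\Lambda(\sigma+\omega)}Q(D)+2mE(\sigma,\omega)=Q(d_0).
\end{equation}
\end{claim}

\begin{proof}[Proof of Claim~\ref{integral}]
By~\eqref{E-prime} and the identity $C=1-\kappa Q$, the derivative of the left side of~\eqref{conserved} is
\begin{align*}
&e^{-\Lambda(\sigma+\omega)}\big[S(D)D'-\Lambda(\alpha^2+\beta^2)Q(D)+m(\alpha-\beta)^2\big]\\
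&\qquad=e^{-\Lambda(\sigma+\omega)}S(D)\big[D'+mI(D;\alpha,\beta)\big]=0 .
\end{align*}
So~\eqref{conserved} holds as long as $D$ exists. Since $2mE(\sigma,\omega)\le2mE(s,t)<Q(d_0)$, the function $D$ stays away from $0$. If $\kappa\le0$, it is bounded above by~\eqref{conserved}. If $\kappa>0$, then Claim~\ref{comparison} shows that $D$ is at most the diameter of $N$, which is less than $r_\kappa$. Thus $D$ exists on $[0,1]$.
\end{proof}

By Claim~\ref{comparison}, $d(X(s),Y(t))\ge D(1)$. Since $Q$ is increasing on $[0,r_\kappa)$, the identity~\eqref{conserved} at $\tau=1$ gives~\eqref{main-ineq}.
\end{proof}

\begin{remark}\label{sharp}
In the space form of curvature $\kappa$, the radius $r(t)$ of a shrinking sphere satisfies
\[
C(r(t))=e^{\Lambda t}C(r(0)),\qquad S(r(t))^2=e^{2\Lambda t}\big(S(r(0))^2-2m\theta(t)\big).
\]
Given $0<s<t$ and $\lambda>1$ close to $1$, take concentric spheres whose initial radii $a<b<r_\kappa/2$ satisfy $S(a)^2=2m\lambda\theta(s)$ and $S(b)^2=2m\lambda\theta(t)$. If $\kappa\neq0$, the formula $C(b-a)=C(a)C(b)+\kappa S(a)S(b)$ gives
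\[
e^{-\Lambda(s+t)}C\big(b(t)-a(s)\big)=C(b-a)-2\Lambda\sqrt{\theta(s)\theta(t)},
\]
which is equality in~\eqref{main-ineq}. If $\kappa=0$, both sides of~\eqref{flat-ineq} equal $2m(\lambda-1)(\sqrt t-\sqrt s)^2$.
\end{remark}

\section{The Key Inequality}\label{key-section}

We need a maximum principle for functions of several points and a smooth upper barrier for the distance.

\begin{lemma}\label{several}
Let $\psi(p,q,z,\tau)$ be smooth. Suppose that its restriction to $\{p\in X_\tau,\ q\in Y_\tau,\ z\in N\}$ has a local minimum at a point where $0<\tau<b$, $\nabla_p\psi\ne0$ and $\nabla_q\psi\neq0$. Let $\xi_i$, $\chi_i$, $\zeta_i$ be finite families of tangent vectors at $p$, $q$, $z$. Suppose that $\sum\xi_i\otimes\xi_i$ and $\sum\chi_i\otimes\chi_i$ are the orthogonal projections onto $(\nabla_p\psi)^\perp$ and $(\nabla_q\psi)^\perp$. Then, at that point,
\[
\psi_\tau\le\sum_i\Hess\psi(v_i,v_i),\qquad v_i=(\alpha\xi_i,\beta\chi_i,\zeta_i).
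\]
The corresponding statement holds if the variable $q$ or the variable $z$ is absent.
\end{lemma}

\begin{proof}
Use normal coordinates centered at $p$, $q$ and $z$. By adding a quartic function, we can make the minimum strict. Give $X$ and $Y$ separate time variables, and minimize
\[
\psi_j=\psi(p',q',z',\tau')+\frac j2(\tau'-\tau'')^2\qquad(p'\in X_{\tau'},\ q'\in Y_{\tau''})
\]
over a small compact neighborhood of $(p,\tau;\,q,\tau;\,z)$. As $j\to\infty$, the minimizers $(p_j,\tau_j';\,q_j,\tau_j'';\,z_j)$ converge to that point.

Apply the theorem on sums~\cite[Theorem~3.2]{CIL} to the zero functions on the three locally compact sets over which $(p',\tau')$, $(q',\tau'')$ and $z'$ range. Choose the parameter in that theorem so small that the resulting symmetric matrices $A_1$, $A_2$, $A_3$ satisfy
\begin{equation}\label{matrix}
A_1\oplus A_2\oplus A_3\le D^2\psi_j+j^{-1}\mathrm{Id}.
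\end{equation}
Each $A_k$, paired with the derivative of $\psi_j$ in the $k$th group of variables, is a limit of second order superjets of the zero function relative to the $k$th set.

The third set is a neighborhood of $z_j$, so $A_3\ge0$. A superjet relative to the first set defines a quadratic polynomial that, after an arbitrarily small increase of its Hessian, has a local minimum on that set. So~\eqref{clock} applies to it. For large $j$ we have $\nabla_{p'}\psi_j\ne0$ at the minimizer, and therefore~\eqref{clock} passes to limits of superjets. The same is true for the second set.

Let $\xi_{ij}\to\xi_i$ be the images of the $\xi_i$ under isometries, converging to the identity, from $(\nabla_p\psi)^\perp$ onto the hyperplane $(\nabla_{p'}\psi_j)^\perp$ at $p_j$. Define $\chi_{ij}\to\chi_i$ in the same way. Regard these as spacetime vectors with zero time component. Then
\begin{align*}
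\partial_{\tau'}\psi_j&\le\alpha(\tau_j')^2\sum_iA_1(\xi_{ij},\xi_{ij})+o(1),\\
\partial_{\tau''}\psi_j&\le\beta(\tau_j'')^2\sum_iA_2(\chi_{ij},\chi_{ij})+o(1).
\end{align*}
The terms $o(1)$ are Christoffel symbols, which tend to zero, multiplied by bounded spatial gradients. The left sides add up to $\psi_\tau$. To bound the sum of the right sides, evaluate~\eqref{matrix} on $(\alpha(\tau_j')\xi_{ij},\,\beta(\tau_j'')\chi_{ij},\,\zeta_i)$ and use $A_3\ge0$. These vectors have no time components, so the term $\frac j2(\tau'-\tau'')^2$ does not contribute. Letting $j\to\infty$ proves the lemma.
\end{proof}

\begin{lemma}\label{variation}
Let $\gamma:[0,\ell]\to N$ be a shortest unit-speed geodesic from $p$ to $z$, where $0<\ell<r_\kappa$. Let $e_0,\dots,e_m$ be an orthonormal basis at $z$, and let $\xi_i$ be the parallel translate to $p$ of the component of $e_i$ normal to $\gamma$. There is a smooth function $\rho\ge d$ on a neighborhood of $(p,z)$ such that, at $(p,z)$,
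\[
\rho=\ell,\qquad\nabla_p\rho=-\gamma'(0),\qquad\nabla_z\rho=\gamma'(\ell),
\]
and such that, for all $a,c\in\RR$,
\[
\sum_i\Hess\rho\big((a\xi_i,ce_i),(a\xi_i,ce_i)\big)\le m\,I(\ell;a,c).
\]
\end{lemma}

\begin{proof}
Given small tangent vectors $\xi$ at $p$ and $\zeta$ at $z$, extend them to parallel fields along $\gamma$, and put
\[
V(r)=\frac{S(\ell-r)\,\xi+S(r)\,\zeta}{S(\ell)} .
\]
Let $\rho(\exp_p\xi,\exp_z\zeta)$ be the length of the curve $r\mapsto\exp_{\gamma(r)}V(r)$. Then $\rho$ is smooth and $\rho\ge d$, and the first variation formula gives its gradient. The variation $\exp_\gamma(\lambda V)$ has geodesic transversal curves, so the second variation formula has no boundary terms. Thus the Hessian of $\rho$ in the direction $(\xi,\zeta)$ is the index form of the normal part of $V$.

For $(\xi,\zeta)=(a\xi_i,ce_i)$, that normal part is $J\xi_i$, where $J$ is given by~\eqref{J} with $b=c$. Since $\sum\xi_i\otimes\xi_i$ is the projection onto $(\gamma')^\perp$, the sum of the index forms is
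\[
\int_0^\ell\big(mJ'^2-\Ric(\gamma',\gamma')J^2\big)\,dr\le m\,I(\ell;a,c).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
Let $\gamma_1$ and $\gamma_2$ be shortest geodesics from $p$ to $z$ and from $q$ to $z$, with unit tangents $T_1$ and $T_2$ at $z$. Fix one orthonormal basis $e_i$ at $z$. Lemma~\ref{variation} gives $\rho_1$ and $\xi_i$ for $\gamma_1$, and $\rho_2$ and $\chi_i$ for $\gamma_2$. Since $F_1,F_2>0$, the smooth function
\[
\psi=F(\rho_1,\rho_2)-\phi
\]
has a local minimum at the given point, in the sense of Lemma~\ref{several}. Its gradients in $p$ and $q$ are nonzero and are tangent to $\gamma_1$ and $\gamma_2$. So that lemma applies with $v_i=(\alpha\xi_i,\beta\chi_i,ce_i)$. Because $d\rho_k(v_i)=c\,e_i\cdot T_k$, we get
\[
-\phi_\tau\le\sum_i\big[F_1\Hess\rho_1(v_i,v_i)+F_2\Hess\rho_2(v_i,v_i)\big]+2\eta c^2|T_1-T_2|^2-c^2\Delta\phi .
\]
Now~\eqref{key-ineq} follows from Lemma~\ref{variation} and $|T_1-T_2|\le2$. The same argument with $\psi=\rho_1-\phi$ gives~\eqref{key-one}.
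\end{proof}

\section{The Case of Equality}\label{equality}

\begin{proof}[Proof of Theorem~\ref{rigid}]
We may assume that $s\le t$. Use the clocks $\sigma=s\tau$ and $\omega=t\tau$, so that $\alpha=\sqrt s$ and $\beta=\sqrt t$. Put
\[
x(z,\tau)=d(z,X_\tau),\qquad y(z,\tau)=d(z,Y_\tau),\qquad D(\tau)=\sqrt{d_0^2-2m(\beta-\alpha)^2\tau},
\]
where $d_0=d(X(0),Y(0))$. By hypothesis $D(1)>0$, so $D$ is positive on an interval $[0,b]$ with $b>1$. The functions $x$ and $y$ are lower semicontinuous. Hence the set
\[
U=\{x>0,\ y>0,\ 0<\tau<b\}
\]
is open. By Theorem~\ref{main}, the function $w=x+y-D$ is nonnegative.

Suppose that a smooth function $\phi$ touches $w$ from below at a point of $U$. Apply~\eqref{key-ineq} to $\phi+D$, with $\eta=0$, with $p$ and $q$ nearest points to $z$, and with $c=(\alpha y+\beta x)/(x+y)$. By~\eqref{split},
\[
c^2\Delta\phi-\phi_\tau-D'\le\frac{m(\beta-\alpha)^2}{x+y}\le\frac{m(\beta-\alpha)^2}D=-D' .
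\]
Since $\alpha\le c\le\beta$, this shows that $w$, and hence $\min\{w,1\}$, is a viscosity supersolution in $U$ of the uniformly parabolic equation
\[
w_\tau=\min\{\alpha^2\Delta w,\ \beta^2\Delta w\}.
\]

Let $z_0$ be the midpoint of a shortest geodesic from $X(s)$ to $Y(t)$. Then $(z_0,1)\in U$ and $w(z_0,1)=0$. By the strong maximum principle~\cite{DL}, there is a $\delta>0$ such that $(z_0,\tau)\in U$ and $w(z_0,\tau)=0$ for $1-\delta<\tau\le1$. Fix $\tau_0\in(1-\delta,1)$, and let $\Omega$ be the component of $\{z:(z,\tau_0)\in U\}$ that contains $z_0$. Every point of $\Omega$ lies in a connected open set $\Omega'\ni z_0$ such that $\Omega'\times(\tau_0-\delta',\tau_0+\delta')\subset U$ for some $\delta'>0$. Applying the strong maximum principle in these cylinders, we see that $w=0$ on an open neighborhood $U'\subset U$ of $\Omega\times\{\tau_0\}$.

\begin{claim}\label{smooth}
The function $x$ is smooth in $U'$, and
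\[
\Delta x=\frac{m(\beta-\alpha)}{Dc},\qquad\text{where }c=\alpha+(\beta-\alpha)\frac xD .
\]
\end{claim}

\begin{proof}[Proof of Claim~\ref{smooth}]
In $U'$ we have $x=D-y$. Thus $x$ is upper semicontinuous as well as lower semicontinuous. By~\eqref{key-one}, for every $k\in\RR$,
\begin{equation}\label{all-k}
x_\tau-k^2\Delta x+\frac{m(k-\alpha)^2}x\ge0
\end{equation}
in the viscosity sense. The same inequality for $y=D-x$, with $\beta$ in place of $\alpha$, says that
\[
x_\tau-k^2\Delta x\le D'+\frac{m(k-\beta)^2}{D-x}
\]
in the viscosity sense. At each point take $k=c$. The two bounds then agree, so $x$ is a viscosity solution of
\[
x_\tau-c^2\Delta x=-\frac{m(\beta-\alpha)^2x}{D^2} .
\]
Here $c\in[\alpha,\beta]$ is a smooth function of $x$ and $\tau$. By the Krylov--Safonov estimate for viscosity solutions~\cite{Wang}, $x$ is H\"older continuous. By Schauder theory, it is then smooth.

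Now~\eqref{all-k} holds classically for all $k$, with equality at $k=c$. Differentiating in $k$ gives $c\,\Delta x=m(c-\alpha)/x$, which is the asserted formula.
\end{proof}

From now on let $\tau=\tau_0$, and let $\lambda=(\beta-\alpha)/(Dc)$. As a function of $x$, it satisfies $\lambda=c'/c$ and $\lambda'=-\lambda^2$. In $\Omega$ we have $|\nabla x|=1$ and $\Delta x=m\lambda$. So Bochner's formula gives
\[
0=|\Hess x|^2-m\lambda^2+\Ric(\nabla x,\nabla x).
\]
Since $\Hess x$ vanishes on $\nabla x$, we have $|\Hess x|^2\ge m\lambda^2$. Equality must hold, and therefore
\begin{equation}\label{hessian}
\Hess x=\lambda\,(g_N-dx\otimes dx).
\end{equation}

If $z\in\Omega$, then shortest geodesics from $z$ to $X_\tau$ and to $Y_\tau$ have total length $D\le\gap(\tau)$. Hence $D=\gap(\tau)$, and the two geodesics join to form a shortest geodesic from $X_\tau$ to $Y_\tau$. Its interior lies in $\Omega$ and is an integral curve of $\nabla x$ along which $x$ runs through $(0,D)$. Thus the flow of $\nabla x$ identifies $\Omega$ with $(0,D)\times\Sigma$, where $\Sigma=\Omega\cap\{x=D/2\}$. This hypersurface is closed in $N$, and so it is complete. By~\eqref{hessian}, the metric has the form $dx^2+c(x)^2g_\Sigma$.
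\end{proof}

\section{Consequences}\label{consequences}

\begin{proof}[Proof of Theorem~\ref{gradient}]
We use only the fact that the sets $\{u\le a\}$ and $\{u\ge a\}$ are weak set flows. This is a standard local property of viscosity solutions; see~\cite{Ilm92} and~\cite[\S8]{HW}. We may assume that $L>0$.

Suppose that $u(p,s)=a<b=u(q,t)$. The flows $\{u\le a\}$ and $\{u\ge b\}$ start at distance at least $(b-a)/L$. So Theorem~\ref{main} gives
\begin{equation}\label{modulus}
Q\Big(\frac{|u(p,s)-u(q,t)|}L\Big)\le e^{-\Lambda(s+t)}Q(d(p,q))+2mE(s,t).
\end{equation}
Since $\theta'+2\Lambda\theta=1$, we have $-\theta\,(\log\theta)''=\theta'/\theta$. Hence, locally uniformly in $t>0$,
\[
E(t,t+k)=\frac{e^{-2\Lambda t}}{8\theta(t)}\,k^2+O(|k|^3).
\]
Also $Q(r)=\frac12r^2+O(r^4)$. Thus~\eqref{modulus} shows that $u$ is locally Lipschitz for $t>0$. At a point where $u$ is differentiable, it shows that
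\[
(\nabla u\cdot v+u_tk)^2\le e^{-2\Lambda t}L^2\Big(|v|^2+\frac{mk^2}{2\theta(t)}\Big)
\]
for all tangent vectors $v$ and all $k\in\RR$. Taking $v=\nabla u$ and $k=2\theta(t)u_t/m$ gives~\eqref{BL}.
\end{proof}

Let $r$ be the distance to a point of the space form. The solution with initial value $r$ is $u=\sqrt{r^2+2mt}$ if $\kappa=0$, and it is given by $C(u)=e^{-\Lambda t}C(r)$ otherwise. Differentiation shows that equality holds in~\eqref{BL}.

Theorem~\ref{gradient} applies in particular to graphs. Let $M$ be a complete $m$-manifold with $\Ric\ge0$, and let $f$ be any entire solution of the graphical flow over $M$ with $L$-Lipschitz initial value. Taking $u(p,z,t)=z-f(p,t)$ on $M\times\RR$, we get
\[
|\nabla f|^2+\frac{2t}m\,f_t^2\le L^2 .
\]

\begin{corollary}[Liouville Theorem]\label{ancient}
Suppose that $\Ric\ge0$.
\begin{enumerate}
\item If $X$ and $Y$ are ancient weak set flows, then
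\[
d\Big(\bigcup_sX(s),\ \bigcup_tY(t)\Big)=\lim_{T\to-\infty}d(X(T),Y(T)).
\]
\item An ancient solution of the level set equation that is Lipschitz in space, with a constant independent of time, does not depend on time.
\item If two properly immersed translators in $M\times\RR$, with $M$ as above, move vertically with the same nonzero velocity, then their distance equals the distance between their projections to $M$.
\end{enumerate}
\end{corollary}

\begin{proof}
The limit in (1) exists by the case $s=t$ of~\eqref{flat-ineq}, and it is clearly at least the left side. For the reverse inequality, start the flows at a time $T<\min\{s,t\}$. Then
\[
d(X(s),Y(t))^2\ge d(X(T),Y(T))^2-2m\big(\sqrt{s-T}-\sqrt{t-T}\big)^2,
\]
and the last term tends to $0$ as $T\to-\infty$. Assertion (2) follows in the same way from~\eqref{modulus} with $p=q$. Assertion (3) is a special case of (1).
\end{proof}

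The next corollary concerns lifetimes. Its first part contains Myers's theorem ($s=t=0$) and Frankel's theorem ($s,t\to\infty$ for static flows). Its second part is a Riemannian version of Theorem~\ref{BM} in which one summand is a ball.

\begin{corollary}\label{lifetimes}
\begin{enumerate}
\item If $\Ric\ge m$, and if $X(s)$ and $Y(t)$ are nonempty, then
\[
d(X(0),Y(0))+\arccos e^{-ms}+\arccos e^{-mt}\le\pi .
\]
\item If $\Ric\ge0$, and if $A_r$ is the closed $r$-neighborhood of a nonempty closed set $A$, then
\[
T(A_r)^{1/2}\ge T(A)^{1/2}+\frac r{\sqrt{2m}} .
\]
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Let $a=\arccos e^{-ms}$ and $b=\arccos e^{-mt}$. Here $Q=1-\cos$, $2m\theta(s)=\sin^2a$ and $2m\theta(t)=\sin^2b$. Since $Q\le2$, inequality~\eqref{main-ineq} gives $\cos d(X(0),Y(0))\ge-\cos(a+b)$.

(2) Let $r>0$, let $X(t)=F_t(A)$, and suppose that $X(s)\ne\emptyset$. Put
\[
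\tau_1=\Big(\sqrt s+\frac r{\sqrt{2m}}\Big)^2,\qquad
\alpha=\sqrt{s/\tau_1},\qquad
R(\tau)=\sqrt{r^2-2m(1-\alpha)^2\tau}.
\]
Then $R(\tau_1)=0$. Let $W(\tau)=\{z:d(z,X(\alpha^2\tau))\le R(\tau)\}$ for $\tau\le\tau_1$, and let $W(\tau)$ be empty afterwards. Suppose that a smooth flow $\Gamma$ of closed hypersurfaces misses $W$ at a time $a\le\tau_1$. By~\eqref{flat-ineq}, at later times $\tau\le\tau_1$,
\[
d\big(\Gamma(\tau),X(\alpha^2\tau)\big)^2>R(a)^2-2m(1-\alpha)^2(\tau-a)=R(\tau)^2 .
\]
Thus $W$ is a weak set flow. It starts from $A_r$, and $W(\tau_1)=X(s)$ is nonempty. Hence $T(A_r)\ge\tau_1$.
\end{proof}

\section{Minkowski Sums}\label{sums}

\begin{theorem}\label{sum-theorem}
Let $X$ and $Y$ be weak set flows in $\RR^{m+1}$, compact or not, and let $\alpha,\beta\ge0$ with $\alpha+\beta=1$. Then the closure $W$ of
\[
\{(p+q,\tau):\ \tau\ge0,\ p\in X(\alpha^2\tau),\ q\in Y(\beta^2\tau)\}
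\]
is a weak set flow, and $W(0)$ is the closure of $X(0)+Y(0)$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{speed} to $X$ and to $Y$. For each $\nu>0$ there is a $\delta>0$ such that the sum at time $\tau'$ lies in the $2\nu$-neighborhood of the sum at time $\tau$ whenever $\tau\le\tau'\le\tau+\delta$. This identifies $W(0)$, and it gives condition (1) of Lemma~\ref{test}.

To check condition (2), let $\phi|W$ have a local minimum at $(z,\tau)$, where $\tau>0$ and $\nabla\phi\ne0$. Choose $\tau_k\to\tau$, $p_k\in X(\alpha^2\tau_k)$ and $q_k\in Y(\beta^2\tau_k)$ with $p_k+q_k\to z$. The flows $X-p_k$ and $Y+p_k$ have the same sum as $X$ and $Y$. After passing to a subsequence, they converge as closed subsets of spacetime to weak set flows $X'$ and $Y'$; see~\cite[\S9]{HW}. The corresponding sum of $X'$ and $Y'$ lies in $W$. Also $0\in X'(\alpha^2\tau)$ and $z\in Y'(\beta^2\tau)$.

Apply Lemma~\ref{several} to $X'$ and $Y'$, with the clocks $\alpha^2\tau$ and $\beta^2\tau$, to the function
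\[
\psi(p,q,\tau)=\phi(p+q,\tau)
\]
at the point $(0,z,\tau)$. Take $\xi_i=\chi_i$ to be an orthonormal basis of $(\nabla\phi)^\perp$. The result is
\[
\phi_\tau\le(\alpha+\beta)^2\sum_i\Hess\phi(\xi_i,\xi_i)=\Delta^\perp\phi .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{BM}]
The inclusion is trivial if $s=t=0$. Otherwise let $\tau=(\sqrt s+\sqrt t)^2$, $\alpha=\sqrt{s/\tau}$ and $\beta=\sqrt{t/\tau}$. Apply Theorem~\ref{sum-theorem} to the level set flows of $A$ and $B$. The weak set flow $W$ starts from $A+B$, so it lies in the level set flow of $A+B$. Therefore
\[
F_s(A)+F_t(B)\subset W(\tau)\subset F_\tau(A+B).
\]
In particular, if $F_s(A)$ and $F_t(B)$ are nonempty, then $T(A+B)^{1/2}\ge\sqrt s+\sqrt t$. Taking the supremum over such $s$ and $t$ completes the proof.
\end{proof}

\end{document}
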